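\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\ve{\varepsilon}
\def\fa{\mathfrak a}\def\fd{\mathfrak d}\def\fg{\mathfrak g}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fp{\mathfrak p}
\def\fP{\mathfrak P}\def\fq{\mathfrak q}
\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}

\title{Primes Which Are Not Sums of Two Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whether a prime $p>3$ is a sum of two rational cubes is decided by its
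class modulo $9$, unless that class is $1$. We prove that infinitely many
primes $p\equiv1\pmod 9$, in fact at least two thirds of them, are not
sums of two rational cubes. More precisely, the $3$-Selmer group of the
curve $x^3+y^3=p$ vanishes for two thirds of these primes and has order
$9$ for the rest. The two cases are distinguished by a cubic spin symbol in
the field of ninth roots of unity, whose equidistribution we establish
unconditionally.
\end{abstract}

\section{Introduction}\label{intro}

One of the oldest questions about cubic curves asks which primes are sums of
two rational cubes. For a cube-free integer $n>2$ the elliptic curve
$$
E_n:\quad x^3+y^3=nz^3
$$
has no rational torsion, so the question is whether $E_p(\Q)$ has positive
rank. It goes back to P\'epin, Lucas and Sylvester that the rank is zero for
odd primes $p\equiv2,5\pmod9$. Sylvester's conjecture, that it is positive
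for $p\equiv4,7,8\pmod 9$, was proved in part by Dasgupta and Voight [DV] and
in full in the recent preprints [BT] and [Op].

There remain the primes $p\equiv1\pmod9$. Here the first descent leaves room
for rank two, and both answers occur: $19$, $37$ and $127$ are sums of two
cubes while $73$, $109$ and $181$ are not. A given prime can be tested by the
second descents of Selmer [Se] and Cassels [Ca1], or by the formulas of
Rodriguez Villegas and Zagier [RZ] for $L(E_p,1)$. Jha, Majumdar and Sury
[JMS] showed that every reduced progression within this class contains
infinitely many primes which are sums of two cubes. In the opposite direction,
Koymans and Smith [KS] found the distribution of the $3$-Selmer ranks of $E_n$
over all integers $n$, and Das and Jha [DJ] showed that $2p$ is not a sum of
two cubes for a positive proportion of the primes $p\equiv1\pmod9$. For
these primes themselves it was not known, as far as we are aware, that
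infinitely many fail to be sums of two cubes. We settle this question.

Fix a progression $a\pmod q$ with $9\mid q$, $(a,q)=1$ and
$a\equiv1\pmod9$. Throughout, $\nu=10^{-8}$.

\begin{theo}\label{main}
Let $e=1$ or $2$. The number of primes $p\le x$, $p\equiv a\pmod q$, for which
$\Sel_3(E_{p^e}/\Q)=0$ is
$$
\tfrac23\,\pi(x;q,a)+O(x^{1-\nu}),
$$
the implied constant depending on $q$. In particular, for at least two thirds
of the primes in the progression, $p^e$ is not a sum of two rational cubes.
\end{theo}

Hence the primes which are sums of two cubes have upper density at most
$5/9$, in place of the classical $2/3$. The true density is expected to be
$1/2$. We do not reach that, and the theorem shows that $3$-descent alone
cannot.

The $3$-Selmer group is controlled by the following symbol. Let $\zeta$ be a
primitive ninth root of unity, $K=\Q(\zeta)$, $\theta=\zeta+\zeta^{-1}$ and
$F=\Q(\theta)$. Both fields have class number one. The automorphism
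$\tau:\zeta\mapsto\zeta^2$ generates the Galois group of $K$, and for
$\xi\in F$ we write $\xi'=\xi^\tau$, $\xi''=\xi^{\tau^2}$. The prime of $F$
above $3$ is $\lambda=2-\theta$. Let $\fP$ be a prime of $K$ above
$p\equiv1\pmod9$. The prime of $F$ below $\fP$ has a generator
$\varpi\equiv\pm1\pmod{\lambda^2}$, which we call {\it primary}, and we put
\begin{equation}\label{spin}
\spin(\fP)=\leg{\varpi'/\varpi''}{\fP},
\end{equation}
where the symbol is the cubic residue symbol of $K$.

\begin{theo}\label{selmer}
Let $p\equiv1\pmod9$ and $e=1$ or $2$. Then
$$
\dim_{\F_3}\Sel_3(E_{p^e}/\Q)=
\begin{cases}
2&\text{if }\ \bigl(\frac3\fP\bigr)\spin(\fP)^e=1,\\
0&\text{otherwise.}
\end{cases}
$$
\end{theo}

For example, if $p=73$ we may take $\varpi=\theta(5-2\theta)$. Modulo $\varpi$
the numbers $\theta,\theta',\theta''$ become $39,59,48$, and
$3\varpi'/\varpi''\equiv-6$, which is not a cube modulo $73$.

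\begin{theo}\label{equi}
For $j=0,1,2$ we have
\begin{equation}\label{eq:equi}
\sum_{\substack{\Nm\fP\le x\\ \Nm\fP\equiv a\ (\mathrm{mod}\ q)}}
\leg3\fP^{j}\spin(\fP)\ll x^{1-\nu},
\end{equation}
where $\fP$ runs over the primes of $K$ of degree one.
\end{theo}

Symbols which compare a prime with its own conjugates were introduced, in the
quadratic case, by Friedlander, Iwaniec, Mazur and Rubin [FIMR]. We use their
reduction of sums over primes, their treatment of bilinear forms, and their
observation that along a line a spin becomes a shifted Dirichlet character.
Cubic spins have been studied by Merikoski [Me] and by Koymans and Uttenthal
[KU] in quartic fields, and conditionally by Fischer and Uttenthal [FU].

Our symbol turns out to be the spin attached to $\tau$, which has order six.
The method of [FIMR] then leads to character sums whose length is the sixth
root of the modulus. These are out of reach of Burgess's bound, and [FIMR]
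assumes a conjecture at this point. We proceed differently. If the modulus
attached to a line factors suitably, its character sum can be estimated by
Heath-Brown's $q$-analogue of van der Corput's method [HB1]. Heath-Brown
restricted to such moduli in [HB2], where a lower bound was enough. For
equidistribution we cannot discard the other points. We therefore let the
direction of the line vary, and we show that the favourable lines in all these
directions together cover the lattice almost evenly.

The paper is arranged as follows. Section~\ref{rec} puts the spin in a form
which makes sense for composite ideals. Section~\ref{lines} constructs the
covering by lines. The congruence sums and the bilinear forms are estimated in
Sections~\ref{cong} and~\ref{bil}, and Section~\ref{end} deduces
Theorems~\ref{equi} and~\ref{main}. Two independent ingredients are left to the
end: the character sum estimate in Section~\ref{char}, and the descent which
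proves Theorem~\ref{selmer} in Section~\ref{desc}.

\section{Cubic Residues and the Spin}\label{rec}

Let $\cO=\Z[\zeta]$. The symbol $(\alpha/\beta)$ is defined for
$\alpha,\beta\in\cO$ with $\beta$ prime to $3$, and it vanishes unless
$(\alpha,\beta)=1$. Since $\tau$ inverts the cube roots of unity,
\begin{equation}\label{galois}
\leg{\alpha^\tau}{\beta^\tau}=\overline{\leg\alpha\beta}.
\end{equation}
We use the reciprocity law [Ne, Chapter VI, \S8] in the following form. If
$\alpha\ne0$ and $\fa$ is the part of $(\alpha)$ prime to $3$, then
\begin{equation}\label{recip}
\leg\alpha\beta=\mu(\alpha,\beta)\leg\beta\fa ,
\end{equation}
where $\mu$ is a cubic Hilbert symbol at the prime above $3$. Every number
congruent to $1$ modulo $9$ is a cube in the completion at that prime. Hence
$\mu(\alpha,\beta)$ depends on $\beta$ only modulo $9$, and the same is true of
$\alpha$ if $\alpha$ is prime to $3$. In particular $(3/\beta)$, and
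$(u/\beta)$ for a unit $u$, depend only on $\beta$ modulo $9$.

In the real subfield we have $\theta^3-3\theta+1=0$ and $\theta'=\theta^2-2$.
Moreover $\Nm_{F/\Q}\lambda=3$ and $\lambda^3=3(1-3\lambda+2\lambda^2)$.

\begin{lem}\label{units}
A unit of $F$ congruent to $\pm1$ modulo $3$ is a cube. Every ideal of $F$ prime
to $3$ has a primary generator $\varpi$, and the ideal determines
$\varpi'/\varpi''$ up to cubes.
\end{lem}

\begin{proof}
The group $(\cO_F/3)^\times/\{\pm1\}$ has order $9$ and exponent $3$. It is
generated by the units $-\theta\equiv1+\lambda$ and
$\lambda^3/3\equiv1-\lambda^2$. The group of units modulo cubes also has order
$9$, so reduction modulo $3$ is an isomorphism between the two. This gives the
first assertion. Any generator becomes primary on multiplication by one of
$1,\theta,\theta^2$. A primary unit $u$ is a power of $\lambda^3/3$ times a cube,
so $u'/u''$ is a cube.
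\end{proof}

Thus \eqref{spin} is well defined. For $\alpha\in\cO$ prime to $3$ put
$$
[\alpha]=\leg{\alpha^\tau}{\alpha},
$$
and put $[\alpha]=0$ for the other $\alpha$.

\begin{lem}\label{seq}
Given $j$, there is a function $\eta$ on $\cO/q\cO$ with $|\eta|\le1$ such that
\begin{equation}\label{an}
a_\fn=\eta(\alpha)[\alpha],\qquad \fn=(\alpha),
\end{equation}
does not depend on the generator $\alpha$, and has the following property. For
a prime $\fP$ of degree one, $\bar a_\fP=(3/\fP)^j\spin(\fP)$ if
$\Nm\fP\equiv a\pmod q$, and $a_\fP=0$ otherwise.
\end{lem}

\begin{proof}
Let $\fP=(\pi)$ lie above $p\equiv1\pmod 9$. We write $\sim$ for equality up to
a cube root of unity depending only on $\pi$ modulo $9$. We may take
$\varpi=u\pi\pi^{\tau^3}$, where $u\in\{1,\theta,\theta^2\}$ is determined by
$\pi$ modulo $3$. Hence
$$
\leg3\fP^j\spin(\fP)\sim
\leg{\pi^\tau}\pi\leg{\pi^{\tau^4}}\pi
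\overline{\leg{\pi^{\tau^2}}\pi}\ \overline{\leg{\pi^{\tau^5}}\pi}.
$$
By \eqref{galois} and \eqref{recip},
$$
\leg{\pi^{\tau^4}}\pi=\leg\pi{\pi^{\tau^2}}\sim\leg{\pi^{\tau^2}}\pi,
\qquad
\overline{\leg{\pi^{\tau^5}}\pi}=\leg\pi{\pi^\tau}\sim[\pi].
$$
The product is therefore $\sim[\pi]^2=\overline{[\pi]}$. So there is a function
$\eta_0$ modulo $q$ such that $\eta_0(\pi)[\pi]$ has the required value for
every generator of every prime of degree one.

For a unit $u$ of $K$ we have
$\eta_0(u\alpha)[u\alpha]=\eta_0(u\alpha)(u^\tau/\alpha)[\alpha]$. This depends
on $u$ only modulo the subgroup of cubes congruent to $1$ modulo $q$, which has
finite index. We take for $\eta(\alpha)$ the mean of
$\eta_0(u\alpha)(u^\tau/\alpha)$ over the cosets.
\end{proof}

\section{A Covering by Lines}\label{lines}

We identify $\cO$ with $\Z^6$ by an integral basis and write $|\alpha|$ for the
Euclidean length. Every ideal $\fn$ has a generator with
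$|\alpha|\ll(\Nm\fn)^{1/6}$. Let $X$ be large and put
$$
\kappa=10^{-5},\qquad V=\lfloor X^\kappa\rfloor,\qquad R=V^6 .
$$

First we choose the directions. There are $\gg R^6/\log R$ prime elements $v$
with $|v|\le R$ and $\Nm v\ge V$. Given fewer than $V$ vectors, the subspaces
spanned by at most five of them contain only $O(V^5R^5)$ lattice points of
length at most $R$. We can therefore select, one at a time, a set $\mathcal V$
of $V$ such primes of which any six are linearly independent over $\Q$.

For $v\in\mathcal V$ put
\begin{equation}\label{gamma}
\gamma_v(\alpha)=\alpha v^\tau-\alpha^\tau v .
\end{equation}
This is unchanged by $\alpha\mapsto\alpha+v$, and it vanishes only for
$\alpha\in\Q v$. Let $\ell\nmid\Nm v$ be a prime which splits completely in $K$.
Then $\cO/\ell^2\cong(\Z/\ell^2)^6$, with $\tau$ permuting the coordinates
cyclically. The coordinates of $\gamma_v(\alpha)/vv^\tau$ are the six
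differences of consecutive coordinates of $\alpha/v$, and any two of these
differences are independent. Hence a given prime above $\ell$ divides
$\gamma_v(\alpha)$ for a proportion $1/\ell$ of the classes $\alpha$, and
\begin{equation}\label{square}
\ell^2\mid\Nm\gamma_v(\alpha)\quad
\text{for a proportion $O(\ell^{-2})$ of the classes $\alpha$ modulo $\ell^2$.}
\end{equation}

Next we choose the moduli. Let $\mathcal Q$ be the set of ideals
$\fq=\fP_0\fP_1\cdots\fP_5$ for which the norms $\ell_i=\Nm\fP_i$ are distinct
rational primes with
\begin{equation}\label{sizes}
X^{1/100}<\ell_0\le2X^{1/100},\qquad
X^{9/10}<\ell_1,\dots,\ell_5\le2X^{9/10}.
\end{equation}
These have norm $\asymp Q=X^{4.51}$, and $|\mathcal Q|\gg Q(\log X)^{-6}$. The
lattice
$$
\Lambda=\Lambda(\fq,v)=\{\alpha\in\cO:\ \fq\mid\gamma_v(\alpha)\}
$$
has index $\Nm\fq$ in $\Z^6$. We call $\fq$ {\it good} for $v$ if the dual
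lattice $\Lambda^*$ has no non-zero vector shorter than $X^{-0.99}$. The divisor
bound shows that this is the usual case. Compare the Type I estimate of
Maynard [Ma].

\begin{lem}\label{good}
For each $v\in\mathcal V$, all but $O(X^{4.48})$ of the ideals in $\mathcal Q$
are good.
\end{lem}

\begin{proof}
Suppose $y\in\Lambda^*$ is primitive and $|y|<X^{-0.99}$. The vectors of
$\Lambda$ orthogonal to $y$ form a lattice of rank five and covolume
$|y|\Nm\fq\ll X^{3.52}$. By Minkowski's theorem in its counting form, this
lattice has $\gg X^{4.75-3.52}=X^{1.23}$ points with $|\alpha|\le X^{0.95}$. Only
$O(X^{0.95})$ of them lie in $\Q v$. On the other hand, the number of pairs
$(\alpha,\fq)$ with $|\alpha|\le X^{0.95}$ and $\fq\mid\gamma_v(\alpha)\ne0$ is
$O(X^{5.7+\ve})$. So there are $O(X^{4.47+\ve})$ ideals which are not good.
\end{proof}

It follows that $\rho_v=\sum_{\fq\ \mathrm{good}}1/\Nm\fq\gg(\log X)^{-6}$. We
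define
\begin{equation}\label{weight}
W_v(\alpha)=\rho_v^{-1}\,
\bigl|\{\fq\text{ good for }v:\ \fq\mid\gamma_v(\alpha)\}\bigr|
\end{equation}
if $\gamma_v(\alpha)\ne0$, and $W_v(\alpha)=0$ otherwise. This weight is
invariant under translation by $v$, and $W_v(\alpha)\ll(X|\alpha|)^\ve$. For a
single $v$ it is far from constant, but its mean over $v$ is close to $1$.

\begin{prop}\label{cover}
We have
$$
\sum_{|\alpha|\le X}\Bigl|\frac1V\sum_{v\in\mathcal V}W_v(\alpha)-1\Bigr|^2
\ll X^{6+\ve}V^{-1}.
$$
\end{prop}

\begin{proof}
Fix a Schwartz function $\omega$ on $\R^6$ with $\omega\ge1$ on the unit ball
and with $\hat\omega$ compactly supported. For $\xi\in\R^6/\Z^6$ put
$$
G_v(\xi)=\sum_\alpha\omega(\alpha/X)\bigl(W_v(\alpha)-1\bigr)e(\xi\cdot\alpha).
$$
By Parseval's identity it suffices to bound $\int|V^{-1}\sum_vG_v|^2$, and we
know that $\int|G_v|^2\ll X^{6+\ve}$.

The factor $W_v-1$ is constant on each line $\alpha+\Z v$, and the Fourier
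transform of $t\mapsto\omega((\alpha+tv)/X)$ is supported within $O(R/X)$ of the
origin. Poisson summation along these lines shows that $G_v(\xi)=0$ unless
\begin{equation}\label{slab}
\|\xi\cdot v\|\ll R/X,
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. Let $\mathfrak M$ be the
set of $\xi$ which satisfy \eqref{slab} for at least six $v\in\mathcal V$.
Outside $\mathfrak M$ we have $|\sum_vG_v|^2\le5\sum_v|G_v|^2$, so that part of the
integral is $O(X^{6+\ve}V^{-1})$.

If $\xi\in\mathfrak M$, Cramer's rule applied to six of the relations
\eqref{slab} gives
$$
\xi=b/k+O(R^6/X),\qquad b\in\Z^6,\quad 1\le k\ll R^6 .
$$
In particular $\mathfrak M$ has measure $O(R^{78}X^{-6})$. For a good $\fq$ we have
by Poisson summation
\begin{multline*}
\sum_{\alpha\in\Lambda}\omega(\alpha/X)e(\xi\cdot\alpha)
-\frac1{\Nm\fq}\sum_{\alpha\in\Z^6}\omega(\alpha/X)e(\xi\cdot\alpha)\\
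=\frac{X^6}{\Nm\fq}\sum_{y\in\Lambda^*\setminus\Z^6}\hat\omega\bigl(X(y-\xi)\bigr).
\end{multline*}
A non-zero term on the right gives a vector $ky-b\in\Lambda^*$ of length
$O(R^{12}/X)$. This vector is not zero, because $k<X^{1/100}$ is prime to the
order $\Nm\fq$ of $\Lambda^*/\Z^6$. That is impossible for good $\fq$, so the
right side vanishes.

We sum over the good $\fq$ and divide by $\rho_v$. The result differs from
$G_v(\xi)$ only through the points $\alpha\in\Q v$. Hence
$G_v(\xi)\ll XQ(\log X)^6\ll X^{5.6}$ on $\mathfrak M$, and the integral over
$\mathfrak M$ is $O(R^{78}X^{5.2})$, which is acceptable.
\end{proof}

\section{The Congruence Sums}\label{cong}

From now on $a_\fn$ is the sequence \eqref{an}, and implied constants may
depend on $q$ and $\ve$.

\begin{prop}\label{typeI}
Uniformly in the ideal $\fd$ we have
\begin{equation}\label{eq:typeI}
A_\fd(x)=\sum_{\substack{\Nm\fn\le x\\ \fd\mid\fn}}a_\fn\ll x^{1-\kappa/12+\ve}.
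\end{equation}
\end{prop}

\begin{proof}
There is a bounded region $D\subset\R^6$ with Lipschitz boundary such that the
non-zero lattice points of $x^{1/6}D$ generate the ideals of norm at most $x$,
each one $18$ times [La, Chapter VI, \S3]. Choose $X\asymp x^{1/6}$ so that
$x^{1/6}D$ lies in the ball $|\alpha|\le X$. We must show that
$A_\fd(x)\ll X^{6-\kappa/2+\ve}$. This is trivial if $\Nm\fd>X^\kappa$, so assume
$\Nm\fd\le X^\kappa$.

We replace $x^{1/6}D$ by the union $\mathcal R$ of those cubes of a grid of mesh
$X^{1-\kappa}$ which it contains. The error is $O(X^{6-\kappa})$, and every line
meets $\mathcal R$ in $O(X^\kappa)$ segments. By Cauchy's inequality and
Proposition~\ref{cover},
\begin{equation}\label{insert}
A_\fd(x)\ll\max_{v\in\mathcal V}\,
\Bigl|\sum_{\alpha\in\mathcal R\cap\fd}W_v(\alpha)\eta(\alpha)[\alpha]\Bigr|
+X^{6-\kappa/2+\ve}.
\end{equation}

Fix $v$, put $w=qv\Nm\fd$, and split the sum into lines $\alpha=\beta+tw$,
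$t\in\Z$. Since $|w|\ll X^{7\kappa}$, there are $O(X^{5+7\kappa})$ such lines with a
point in the ball. On each of them $W_v(\alpha)$, $\eta(\alpha)$,
$\gamma=\gamma_v(\alpha)$ and the classes of $\alpha$ modulo $\fd$ and modulo
$9v$ are constant.

We discard the lines on which $v\mid\alpha$. We also discard those on which
$\ell^2\mid\Nm\gamma$ for some completely split prime $\ell$ in
$(X^{1/100},2X^{1/100}]$. By \eqref{square} these lines contain
$O(X^6V^{-1}+X^{6-1/100})$ points of the ball, so they contribute
$O(X^{6-\kappa+\ve})$.

Consider one of the remaining lines on which $W_v\ne0$ and $\alpha$ is prime to
$3$. By \eqref{gamma} we have $\gamma\equiv-v\alpha^\tau\pmod\alpha$. Let $\fg$ be
the part of $(\gamma)$ prime to $3$. Then \eqref{recip} gives
$$
[\alpha]=\overline{\leg v\alpha}\leg\gamma\alpha=c\leg{\beta+tw}{\fg},
$$
where $|c|=1$ and $c$ does not depend on $t$. The ideal $\fg$ is divisible by
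some $\fq\in\mathcal Q$, whose prime $\ell_0$ divides $\Nm\fg$ exactly once.
Also $\Nm\fg\ll(XR)^6$ and $\Nm w\ll X^{42\kappa}$. So Lemma~\ref{short} below
applies, and each segment of the line contributes $O(X^{1-1/6400+\ve})$. The
sum in \eqref{insert} is therefore
$$
\ll X^{6-\kappa+\ve}+X^{6+8\kappa-1/6400+\ve}\ll X^{6-\kappa+\ve}. \qedhere
$$
\end{proof}

\section{The Bilinear Forms}\label{bil}

Here we follow the argument of [FIMR, Section 7], with the cubic symbol in
place of the quadratic one.

\begin{prop}\label{typeII}
For any complex numbers with $|b_\fm|\le1$, $|c_\fn|\le1$ we have
\begin{equation}\label{eq:typeII}
\mathcal B(M,N)=\sum_{\Nm\fm\le M}\ \sum_{\Nm\fn\le N}b_\fm c_\fn a_{\fm\fn}
\ll(M+N)^{1/36}(MN)^{35/36+\ve}.
\end{equation}
\end{prop}

\begin{proof}
By symmetry we may assume $M\le N$. For $\alpha,\beta$ prime to $3$ we have
$$
[\alpha\beta]=[\alpha][\beta]\chi_\alpha(\beta),\qquad
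\chi_\alpha(\beta)=\leg{\alpha^\tau}\beta\leg{\beta^\tau}\alpha
=\mu(\alpha^\tau,\beta)\leg\beta{\alpha^\tau}
\overline{\leg\beta{\alpha^{\tau^{-1}}}}.
$$
Thus $\chi_\alpha$ is a character modulo $9\Nm\alpha$, which we extend by zero to
the $\beta$ not prime to $3$. Suppose a rational prime divides
$\Nm\alpha_1\alpha_2$ exactly once, and let $\fP$ be the corresponding factor of
$\alpha_1\alpha_2$. Then $\fP^\tau\ne\fP^{\tau^{-1}}$, so
$\chi_{\alpha_1}\bar\chi_{\alpha_2}$ is non-trivial at $\fP^\tau$ and has mean
zero.

Choose generators $\alpha$ of $\fm$ and $\beta$ of $\fn$ with
$|\alpha|\ll M^{1/6}$ and $|\beta|\ll N^{1/6}$. After fixing their classes modulo
$q$ and changing the coefficients, we have to estimate
$$
S=\sum_\alpha\Bigl|\sum_\beta c_\beta\chi_\alpha(\beta)\Bigr|.
$$
H\"older's inequality and the multiplicativity of $\chi_\alpha$ give
$$
S^{18}\ll M^{17}N^\ve\sum_\delta\Bigl|\sum_\alpha z_\alpha\chi_\alpha(\delta)\Bigr|,
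$$
where $|z_\alpha|=1$ and $\delta$ runs over a cube of side $\asymp N^3$ containing
all products of eighteen of the $\beta$. By Cauchy's inequality, the square of
the last double sum is
$$
\ll N^{18}\sum_{\alpha_1,\alpha_2}
\Bigl|\sum_\delta\chi_{\alpha_1}\bar\chi_{\alpha_2}(\delta)\Bigr|.
$$
For $O(M^{1+\ve})$ pairs the norm of $\alpha_1\alpha_2$ is squarefull, and then we
bound the inner sum by $O(N^{18})$. For the other pairs the character has mean
zero and period $O(M^2)$ in each coordinate, so the inner sum is
$O(M^2N^{15})$. As $M\le N$, the total is $O(M^{1+\ve}N^{36})$. Hence
$S\ll M^{35/36}N^{1+\ve}$, which is \eqref{eq:typeII}.
\end{proof}

\section{Proof of the Density Theorems}\label{end}

We quote Proposition 5.2 of [FIMR]. Let $|a_\fn|\le1$ be a sequence indexed by
the ideals of a number field, and let $0<\vartheta_1,\vartheta_2<1$. Suppose that
$A_\fd(x)\ll x^{1-\vartheta_1+\ve}$ uniformly in $\fd$, and that
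$$
\mathcal B(M,N)\ll(M+N)^{\vartheta_2}(MN)^{1-\vartheta_2+\ve}
$$
for all coefficients bounded by the von Mangoldt function and the divisor
function respectively. Then
$$
\sum_{\Nm\fn\le x}a_\fn\Lambda(\fn)\ll
x^{1-\vartheta_1\vartheta_2/(2+\vartheta_2)+\ve},
$$
where $\Lambda(\fn)$ is the von Mangoldt function.

Such coefficients are $O((MN)^\ve)$, so Propositions~\ref{typeI}
and~\ref{typeII} supply the hypotheses with $\vartheta_1=\kappa/12$ and
$\vartheta_2=1/36$. The saving is $\kappa/876>\nu$. Higher powers of primes, and
primes of degree greater than one, contribute $O(x^{1/2+\ve})$. Partial summation
and Lemma~\ref{seq} now give Theorem~\ref{equi}.

Put $s(\fP)=(3/\fP)\spin(\fP)^e$. Either $s$ or $\bar s$ is one of the summands
in \eqref{eq:equi}. By Theorem~\ref{selmer}, for each of the six primes $\fP$
above $p$, the quantity $\frac13(2-s(\fP)-\bar s(\fP))$ is $1$ if
$\Sel_3(E_{p^e}/\Q)=0$ and is $0$ otherwise. Summing over $\fP$ we obtain
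Theorem~\ref{main}.

\section{Short Character Sums to Factorable Moduli}\label{char}

This section proves the estimate used in Section~\ref{cong}. The method is
that of Heath-Brown [HB1] and Graham and Ringrose [GR].

\begin{lem}\label{short}
Let $\ell_0,\dots,\ell_5$ be distinct primes satisfying \eqref{sizes}. Let $\fg$
be an ideal prime to $3$ such that $\Nm\fg\le X^{6.01}$,
$\ell_0\cdots\ell_5\mid\Nm\fg$ and $\ell_0^2\nmid\Nm\fg$. Let $\beta,w\in\cO$ with
$0<\Nm w\le X^{1/100}$. Then, for any interval $J$ of length at most $2X$,
$$
\sum_{t\in J}\leg{\beta+tw}{\fg}\ll X^{1-1/6400}.
$$
\end{lem}

\begin{proof}
Write $\fg=\fg_0\fg_1\cdots\fg_5$, where for $1\le i\le5$ the ideal $\fg_i$ is the
part of $\fg$ above $\ell_i$. The summand factors as $\phi_0(t)\cdots\phi_5(t)$
accordingly. For $i\ge1$ the function $\phi_i$ has period $\ell_i$. The function
$\phi_0$ has period $r$, the product of the primes dividing $\Nm\fg_0$, and
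$\Nm\fg_0\le X^{1.51}$.

Put $H=\lfloor X^{1/100}\rfloor$ and $\Delta_d\psi(t)=\psi(t+d)\bar\psi(t)$. Let
$|\psi|\le1$ and $i\ge1$. We average over the shifts $t\mapsto t+h\ell_i$,
$0\le h<H$, which leave $\phi_i$ fixed, and apply Cauchy's inequality. Since
$H\ell_i\le X$, this gives
$$
\Bigl|\frac1X\sum_{t\in J}\phi_i(t)\psi(t)\Bigr|^2\ll
\frac1H+\Bigl|\frac1X\sum_{t\in J'}\Delta_{h\ell_i}\psi(t)\Bigr|
$$
for some $1\le h<H$ and some interval $J'\subset J$. Differencing preserves
periods, so five such steps remove $\phi_1,\dots,\phi_5$. If $T$ is the sum in the
lemma, we obtain
\begin{equation}\label{vdc}
|T/X|^{32}\ll\frac1H+\Bigl|\frac1X\sum_{t\in J'}\Phi(t)\Bigr|,\qquad
\Phi=\Delta_{d_1}\cdots\Delta_{d_5}\phi_0,
\end{equation}
with $d_i=h_i\ell_i$ and $1\le h_i<H$.

The complete sum $S(k)=\sum_{t\,(\mathrm{mod}\ r)}\Phi(t)e(kt/r)$ is a product of
sums to the prime moduli $\ell\mid r$. Suppose that $\ell$ divides $\Nm\fg_0$
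exactly once and $\ell\nmid h_1\cdots h_5\Nm w$. Then the factor of $\phi_0$ at
$\ell$ is a constant times $\chi(t+b)$, with $\chi$ a cubic character modulo
$\ell$. The factor of $\Phi$ is $\chi$ evaluated at a rational function with at
most $32$ zeros and poles. Up to translation and sign, the divisor of this
function modulo $3$ is the element
$$
\prod_{i=1}^5(1-Y^{-d_i})\in\F_3[Y]/(Y^\ell-1).
$$
This element is not zero, as one sees by putting for $Y$ a primitive $\ell$-th
root of unity in $\bar\F_3$. So the rational function is not a constant times a
cube, and Weil's theorem bounds the sum modulo $\ell$ by $O(\ell^{1/2})$. For
the other primes $\ell\mid r$ we use the trivial bound $\ell$. Hence
$$
S(k)\ll X^\ve\bigl(H^5\,\Nm w\,\Nm\fg_0\bigr)^{1/2}\ll X^{0.79}.
$$
The prime $\ell_0$ is one of those to which Weil's theorem applies, so we also
have $S(0)\ll r\ell_0^{-1/2}$. Completing the sum, we find
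$$
\sum_{t\in J'}\Phi(t)\ll X\,\frac{|S(0)|}r+\max_k|S(k)|\log X\ll X^{1-1/200}.
$$
The lemma follows from \eqref{vdc}.
\end{proof}

\section{The Spin and the 3-Selmer Group}\label{desc}

It remains to prove Theorem~\ref{selmer}. We carry out a second descent in the
tradition of [Se] and [Ca1], arranged so that it takes place in the fixed field
$F$. Put $n=p^e$ and $E=E_n$. Let $E'$ be the curve $Y^2+nY=X^3$, which has good
reduction outside $3p$. There are dual isogenies $\varphi:E\to E'$ and
$\hat\varphi:E'\to E$, with kernels $\mu_3$ and $\Z/3\Z$, and an exact sequence
\begin{equation}\label{exact}
0\to E'(\Q)[\hat\varphi]\to\Sel_\varphi(E)\to\Sel_3(E)\to\Sel_{\hat\varphi}(E').
\end{equation}
By a theorem of Cassels [Ca2] (see also [KS, Section 1.3]), the image of the
last map is the kernel of an alternating pairing on $\Sel_{\hat\varphi}(E')$.

We begin by recalling the classical first descent.

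\begin{lem}\label{first}
The group $\Sel_\varphi(E)\subset\Q^\times/\Q^{\times3}$ is generated by $p$. The
group $\Sel_{\hat\varphi}(E')\subset H^1(\Q,\Z/3\Z)$ has as a basis the cubic
characters $\chi_9$ and $\chi_p$ of conductors $9$ and $p$.
\end{lem}

\begin{proof}
The descent map for $\varphi$ sends a point of $E'$ to $Y$ modulo cubes, where
$Y(Y+n)=X^3$. At $\ell\ne p$ the valuation of $Y$ is divisible by $3$. At $p$,
comparing the valuations of $Y$ and $Y+n$ shows that the image is generated by
$p$, which comes from the rational point $(0,-n)$. This proves the first
assertion.

At $3$ the image is trivial. Indeed, $n$ is a cube in $\Q_3$. If $Y$ or $Y+n$ is
not a unit, its valuation is a non-zero multiple of $3$, and it follows that $Y$
is a cube. If both are units, then $Y(Y+n)\equiv2\pmod9$, which is impossible.

The local conditions for $\hat\varphi$ are the annihilators of those for
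$\varphi$. So $\Sel_{\hat\varphi}(E')$ consists of the cubic characters
unramified outside $3p$ whose local component at $p$ is trivial on the element
$p$. Both $\chi_p$ and $\chi_9$ qualify, the latter because $p\equiv1\pmod9$.
\end{proof}

By \eqref{exact}, $\Sel_3(E)$ is the kernel of an alternating form on a plane.
It has dimension $2$ if $\chi_9$ lifts to $\Sel_3(E)$, and dimension $0$
otherwise.

Put $L=x-\theta y$, so that $f=LL'L''=x^3-3xy^2+y^3$. With $g=xy(x-y)$ and
$h=x^2-xy+y^2$ we have the identity $(2f-3g)^3+(f+3g)^3=9fh^3$. Hence the curve
$$
C:\quad f(x,y)=3nz^3
$$
maps to $E$ by $(2f-3g:f+3g:3zh)$, with degree $3$. Since $\ker\varphi$ is the
only rational subgroup of order $3$ in $E$, this is a $\hat\varphi$-covering.
The fibre over the origin consists of $P=(\theta:1:0)$ and its conjugates
$P',P''$, so the class of $C$ is $\chi_9^{\pm1}$. This class lifts to $\Sel_3(E)$
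if and only if there is a $\varphi$-covering $D\to C$ over $\Q$ with points
everywhere locally.

The function $L'/L''$ has divisor $3(P'-P'')$, and $P'-P''$ generates
$\ker\hat\varphi$. So the $\varphi$-coverings of $C$ are the coverings of degree
$3$ on which $L'/L''$ becomes a cube over $\bar\Q$.

For a prime $\fp$ of $F$ above $p$, with primary generator $\varpi$, put
$\delta=\lambda\varpi^e$ and consider the condition
\begin{equation}\label{cond}
\frac{\delta'(\theta-\theta'')}{\delta''(\theta-\theta')}\quad
\text{is a cube modulo }\fp .
\end{equation}
We have $\theta-\theta'=\lambda(1+\theta)$ and $\lambda'=\lambda(2+\theta)$. If
$t=\theta''$, then $\theta=t^2-2$ and $(1-t^2)^3=3t(1-t)$. It follows that
$$
\frac{\lambda'(\theta-\theta'')}{\lambda''(\theta-\theta')}
=\frac{t^2}{1-t}=3\Bigl(\frac t{1-t^2}\Bigr)^3 .
$$
Thus \eqref{cond} says precisely that $(3/\fP)\spin(\fP)^e=1$. By conjugation it
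does not depend on the choice of $\fp$. The next lemma therefore completes the
proof of Theorem~\ref{selmer}.

\begin{lem}\label{second}
The curve $C$ has a $\varphi$-covering with points everywhere locally if and only
if \eqref{cond} holds.
\end{lem}

\begin{proof}
Let $D$ be such a covering. By Hilbert's Theorem 90 there is an
$\epsilon\in F^\times$ such that $L'/L''$ is $\epsilon$ times a cube in $F(D)$. So
for every prime $\ell$ there is a point of $C(\Q_\ell)$, with $x,y$ coprime in
$\Z_\ell$ and $z\ne0$, at which
\begin{equation}\label{local}
L'/L''\equiv\epsilon\quad\text{modulo cubes in }(F\otimes\Q_\ell)^\times .
\end{equation}
For $\ell\ne3$ the numbers $L,L',L''$ are pairwise coprime, with product $3nz^3$.
Hence for $\ell\nmid3p$ all valuations of $L$ are divisible by $3$. For $\ell=p$
exactly one prime $\fp$ divides $L$, to an exponent congruent to $e$ modulo $3$.
We use this $\fp$ to define $\delta$.

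For $\ell=3$ we have $3\mid f(x,y)$, so $x\equiv2y\pmod3$ and
$$
L/\lambda=y+(x-2y)/\lambda\equiv\pm1\pmod{\lambda^2}.
$$
Thus $u=L/\delta\equiv\pm1\pmod{\lambda^2}$. The Galois group, being of order $3$,
acts trivially on $(\lambda^2)/(\lambda^3)$, so $u'/u''\equiv1\pmod3$.

These facts and \eqref{local} show that $\epsilon\delta''/\delta'$ is a cube times
a unit of $F$, and that this unit is congruent to $\pm1$ modulo $3$. By
Lemma~\ref{units}, $\epsilon$ is $\delta'/\delta''$ times a cube. Finally, at the
$p$-adic point we have $x\equiv\theta y\pmod\fp$, whence
$L'/L''\equiv(\theta-\theta')/(\theta-\theta'')\pmod\fp$. Now \eqref{local} gives
\eqref{cond}.

Conversely, assume \eqref{cond}. Let $\xi$ be a variable in the
three-dimensional $\Q$-space $F$, and consider the plane cubic
$$
D:\quad\Tr_{F/\Q}\bigl((\theta'-\theta'')\delta\xi^3\bigr)=0 .
$$
The equation says that $\delta\xi^3$ has the form $x-\theta y$. Together with
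$z=\pm\Nm_{F/\Q}\xi$ this defines a map $D\to C$ of degree $3$, and it is a
$\varphi$-covering because $L'/L''=(\delta'/\delta'')(\xi'/\xi'')^3$. Over $F$
the curve is diagonal:
$$
(\theta'-\theta'')\delta\,\xi_0^3+(\theta''-\theta)\delta'\,\xi_1^3
+(\theta-\theta')\delta''\,\xi_2^3=0 .
$$
So $D$ has good reduction, and hence a point, at every $\ell\nmid3p$. Being a
cubic, it has a real point. By \eqref{cond} it has a point with $\xi_0=0$ over
$\Q_p=F_\fp$.

There remains the prime $3$. The units of $F_\lambda$ modulo cubes form a group
of order $27$. Those congruent to $\pm1$ modulo $3$ form a subgroup of order $3$.
It is generated by $4$, which is not a cube in $F_\lambda$ because
$\Q_3(\sqrt[3]4)$ is not normal over $\Q_3$. Since $\varpi$ is primary,
$\varpi^e\equiv\pm(1+3k/\lambda)\pmod3$ for some $k\in\Z$. Hence
$\delta\xi^3=4^i(\lambda+3k)$ for some $i$ and some $\xi\in F_\lambda^\times$. The
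right side has the form $x-\theta y$, so $\xi$ is a point of $D(\Q_3)$.
\end{proof}

\end{document}
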